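\documentclass{elsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}
\begin{frontmatter}
\title{On the Quasiconformal Invariance of Nurowski's Conformal Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generic rank two distribution on a five--manifold gives rise to Nurowski's conformal structure, and also to Carnot--Carath\'eodory distances. We prove that the conformal structure is determined by the metric space alone, even if this is known only up to quasiconformal homeomorphisms. More precisely, any locally quasiconformal homeomorphism between two such manifolds is smooth, preserves the distributions, and is a conformal isometry for Nurowski's structures. No assumption on differentiability, on the curvature, or on the size of the distortion is needed.

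For the flat distribution, this proves the regularity conjecture of Kleiner, M\"uller and Xie in the case of the Cartan group.
\end{abstract}
\end{frontmatter}

\section{Introduction}\label{1}
Since E.~Cartan's article \cite{Cartan} it has been known that a generic rank two distribution $\cH$ on a five--manifold $M$ has a curvature, and that the flat model has the split real form of $G_2$ as its symmetry group. P.~Nurowski \cite{Nurowski} found that $\cH$ induces a conformal structure of signature $(2,3)$. A.~\v Cap and K.~Sagerschnig \cite{CS} obtained this structure directly. They attach a metric $g_\al$ to each generalized contact form $\al$, and their main theorem says that the class $[g_\al]$ depends only on the smooth distribution $\cH$. A construction from abnormal extremals is given in \cite{AZ}, and the resulting conformal structures are characterized in \cite{HS}. All these descriptions use the smooth structure of $M$ and several derivatives of $\cH$.

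A much coarser object attached to $\cH$ is the Carnot--Carath\'eodory distance defined by a bundle metric on $\cH$. By work of P.~Pansu \cite{Pansu} and of G.~Margulis and G.~Mostow \cite{MM}, quasiconformal homeomorphisms for such distances preserve tangent cones. In our situation this gives no information, since every tangent cone is the Cartan group $N$, the free three--step nilpotent group on two generators. Questions on what else is preserved are raised in \cite[1.4]{Pansu2}.

Even for $N$ itself, the answer has not been known. B.~Kleiner, S.~M\"uller and X.~Xie \cite{KMX} conjecture that quasiconformal maps are smooth on every Carnot group whose local contact maps form a finite dimensional family. This is known if all graded automorphisms are conformal \cite{CC}, and for unipotent triangular matrices of size at least four \cite{KMX2}. Neither case includes $N$. For $N$, smoothness was proved for contact maps of class $C^2$ by A.~Ottazzi and B.~Warhurst \cite{OW}, and for those of class $C^1$ by A.~Austin \cite{Austin} and J.~Lelmi \cite{Lelmi}. According to \cite{KMX}, Lelmi's argument extends to maps which are bi--Lipschitz in the Euclidean sense. These results, which are the closest to ours, concern the flat distribution and need derivatives transversal to it. A map which is bi--Lipschitz for the Carnot--Carath\'eodory distance is a priori only H\"older continuous of exponent $1/3$ in coordinates.

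Here we show that the invariance theorem of \cite{CS} holds in the quasiconformal category, for arbitrary curvature. We prove in Theorem \ref{main} that any locally quasiconformal homeomorphism $f:(M,\cH)\to(M',\cH')$ is a smooth equivalence of distributions, so that $f^*g_{\al'}$ is conformal to $g_\al$. Thus the quasiconformal class of the metric space determines the smooth structure, the distribution and Nurowski's conformal class.

In section \ref{2} we treat homeomorphisms with continuous derivatives along $\cH$. We combine the rigidity of singular curves, discovered by R.~Bryant and L.~Hsu \cite{BH}, with a regularity theorem of A.~Katok and R.~Spatzier \cite{KS}. In section \ref{3} we prove that quasisymmetric homeomorphisms of $N$ are affine. The main new observation is that the pullback theorem of \cite{KMX}, applied to suitable two--forms on $N$, produces integrands which have a sign. This leads to a Caccioppoli inequality. The blow--up argument that follows is modelled on partial regularity theory, see \cite{Evans}, and the device of conjugating left translations comes from \cite{OW,Austin}. In section \ref{4} we pass to curved distributions by a second blow--up.

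\section{Homeomorphisms with continuous horizontal derivatives}\label{2}
After fixing terminology, we show that a homeomorphism with continuous invertible derivatives along the distribution preserves singular curves. We then deduce smoothness from its action on the space of these curves.

\subsection{Distributions and distances}\label{2.1}
All manifolds and distributions are smooth. A rank two distribution $\cH$ on a five--manifold $M$ is \textit{generic} if each local frame $Y_1,Y_2$ of $\cH$ is completed to a frame of $TM$ by
\begin{equation}\label{frame}
Y_3=[Y_1,Y_2],\qquad Y_4=[Y_1,Y_3],\qquad Y_5=[Y_2,Y_3].
\end{equation}
We write $T^{-2}M$ for the span of $Y_1,Y_2,Y_3$, and call vectors and curves tangent to $\cH$ \textit{horizontal}. Given a bundle metric on $\cH$, the distance $d(x,y)$ is the infimum of the lengths of horizontal curves from $x$ to $y$. Different bundle metrics give locally bi--Lipschitz equivalent distances. Closed balls are denoted by $U(x,r)$, and differential equations on a ball are understood to hold in its interior.

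\begin{defn}
Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding $f$ between metric spaces is \textit{$\eta$--quasisymmetric} if
$$
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)
$$
whenever $x\ne z$. A homeomorphism $f:M\to M'$ is \textit{locally quasiconformal} if each point has a neighborhood on which $f$ is $\eta$--quasisymmetric for some $\eta$.
\end{defn}

This notion is independent of the bundle metrics and includes locally bi--Lipschitz homeomorphisms. By \cite{HK,HKST}, it also includes the homeomorphisms which are quasiconformal in the usual sense of bounded infinitesimal distortion of balls. We use the following facts from \cite[Chapters 10 and 11]{Heinonen}. Inverses and compositions of quasisymmetric maps are quasisymmetric, with control on $\eta$. Quasisymmetric maps are H\"older continuous on balls. Families of $\eta$--quasisymmetric maps which are normalized at two points are equicontinuous, and their non--constant limits are $\eta$--quasisymmetric.

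\begin{defn}
A continuous map $f:M\to M'$ is \textit{of class $C^1_\cH$} if there is a continuous bundle map $A:\cH\to\cH'$ over $f$, invertible on each fiber, such that for each horizontal $C^1$--curve $\ga$ the curve $f\circ\ga$ is $C^1$ with derivative $A\ga'$.
\end{defn}

\subsection{Singular curves}\label{2.2}
We recall some material from \cite{BH} and \cite[Section 4]{IKY}. Let $p:\cP\to M$ be the bundle of lines in $\cH$. We use the fiber coordinate $s$ corresponding to the line spanned by $Y_1+sY_2$. Let $\cD\subset T\cP$ be spanned by $\partial_s,Y_1,Y_2,Y_3$ and $Y_4+sY_5$. There is a unique function $\rho$ such that $\chi=Y_1+sY_2+\rho\partial_s$ satisfies $[\chi,Y_4+sY_5]\in\cD$. Modulo $\partial_s$ we have
\begin{equation}\label{chi}
[\chi,\partial_s]=-Y_2,\qquad[\chi,Y_2]=Y_3,\qquad[\chi,Y_3]=Y_4+sY_5.
\end{equation}
So $\cD$ is invariant under the flow of $\chi$. Moreover $[\partial_s,Y_4+sY_5]=Y_5$, whence $[\cD,\cD]=T\cP$.

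An immersed horizontal $C^1$--curve $\ga$ is \textit{singular} if it is a critical point of the endpoint map on the Banach manifold of horizontal $C^1$--curves with the same initial point. If $\ga'=u_1Y_1+u_2Y_2$, this means that there is a nonzero covector field $\mu$ along $\ga$ which annihilates $\cH$ and satisfies $\frac{d}{dt}\mu(\xi)=\sum u_i\mu([Y_i,\xi])$ for all vector fields $\xi$. Inserting $Y_1,Y_2,Y_3$ gives $\mu(Y_3)=0$ and $\mu(u_1Y_4+u_2Y_5)=0$. One more derivative gives $s'=u_1\rho$ for $s=u_2/u_1$. In this way, the singular curves are exactly the projections of the leaves of the line field spanned by $\chi$.

The first half of the next proof is the rigidity theorem of \cite{BH}. We include it since we have to compare with curves that are only $C^1$.

\begin{lem}\label{singular}
If $f:M\to M'$ is a homeomorphism such that $f$ and $f^{-1}$ are of class $C^1_\cH$, then $f$ maps singular curves to singular curves.
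\end{lem}
\begin{pf}
Near a point of a singular curve $\ga$, choose coordinates $(t,y,z)\in\R\times\R\times\R^3$ such that $\ga(t)=(t,0,0)$ and $\cH$ is spanned by $Y_1=\partial_t+V(t,y,z)\cdot\partial_z$ and $Y_2=\partial_y$. Then $V(t,0,0)=0$, and there is a nonzero row vector $\mu(t)$ with $\mu'=-\mu V_z$ and $\mu V_y=0$ along $\ga$. The covector $\mu\,dz$ annihilates $Y_1,\dots,Y_4$. Hence it does not annihilate $Y_5$, which means that $\mu V_{yy}\ne0$.

A horizontal curve which is $C^1$--close to $\ga|_{[0,T]}$ and has the same endpoints is a graph over $[0,T]$, with $z'=V(t,y,z)$ and $z(0)=z(T)=0$. Gronwall's lemma gives $\|z\|_\infty\le C\sqrt T\|y\|_{L^2}$. Further,
$$
0=\int_0^T(\mu z)'\,dt=\int_0^T\left(\tfrac12\mu V_{yy}(t,0,0)y^2+O(|y|^3+|y||z|+|z|^2)\right)dt.
$$
The error is at most $C(\|y\|_\infty+T)\|y\|^2_{L^2}$. If $T$ and $\|y\|_\infty$ are small, this forces $y=0$ and $z=0$.

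Fix such a $T$ and suppose that $c=f\circ\ga|_{[0,T]}$ is not singular. Near $c$, fixing the endpoint then defines a submanifold of codimension five in the manifold of horizontal curves starting at $c(0)$. The variations which are everywhere tangent to $c$ have infinite codimension. So this submanifold contains curves converging to $c$ in $C^1$ which do not lie in the image of $c$. Their preimages under $f$ converge to $\ga|_{[0,T]}$ in $C^1$, which contradicts the first part.\qed
\end{pf}

\subsection{Smoothness}\label{2.3}
We need the following special case of the regularity theorem of \cite{KS}. Let $V_1,\dots,V_k$ be pointwise independent smooth vector fields which, together with the brackets $[V_i,V_j]$, span the tangent bundle. If $h$ is a continuous function such that $V_j^mh$ exists and is continuous for all $j$ and $m$, then $h$ is smooth.

\begin{thm}\label{C1}
If $f:M\to M'$ is a homeomorphism such that $f$ and $f^{-1}$ are of class $C^1_\cH$, then $f$ is a smooth diffeomorphism and $Tf(\cH)=\cH'$.
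\end{thm}
\begin{pf}
The bundle map $A$ induces a homeomorphism $\tilde f:\cP\to\cP'$. By Lemma \ref{singular}, it maps leaves of $\chi$ to leaves of $\chi'$. Choose flow boxes $O\subset\cP$ and $O'\subset\cP'$ with $\tilde f(O)\subset O'$, and let $q:O\to L$ and $q':O'\to L'$ be the projections to the leaf spaces. There is a continuous map $\hat f:L\to L'$ with $\hat f\circ q=q'\circ\tilde f$. The distribution $\cD$ descends to a rank four distribution $\hat\cD$ on $L$ with $[\hat\cD,\hat\cD]=TL$.

Fix a leaf $\ell\in L$. By \eqref{chi}, the vectors $T_zq\cdot\partial_s$ for $z\in\ell$ span $\hat\cD_\ell$. Choose $z_1,\dots,z_4\in\ell$ for which they form a basis. Let $\Sigma_j\subset M$ be a hypersurface through $p(z_j)$ transversal to the line $z_j$. Then $q$ maps a neighborhood of $z_j$ in $p^{-1}(\Sigma_j)$ diffeomorphically onto a neighborhood of $\ell$. It carries $\partial_s$ to a vector field $V_j$, and $V_1,\dots,V_4$ is a frame of $\hat\cD$ near $\ell$.

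On the fiber over $x$, the map $\tilde f$ is a projective transformation, which depends continuously on $x$. So $\hat f(q(x,s))=q'(\tilde f(x,s))$ is smooth in $s$, and all its $s$--derivatives are continuous in $(x,s)$. Thus $V_j^m\hat f$ is continuous for all $j$ and $m$, and $\hat f$ is smooth by \cite{KS}. The same holds for $f^{-1}$, so $\hat f$ is a local diffeomorphism.

Define $\iota:O\to\mathbb P(TL)$ by $\iota(z)=\R\,T_zq\cdot\partial_s$, and likewise $\iota'$. By the first equation in \eqref{chi}, these maps are immersions. Differentiating $\hat f\circ q=q'\circ\tilde f$ in $s$ gives $\iota'\circ\tilde f=\mathbb P(T\hat f)\circ\iota$. As $\tilde f$ is continuous, it is therefore smooth. Hence $f$ is smooth, and by symmetry so is $f^{-1}$.\qed
\end{pf}

\section{Quasisymmetric maps of the flat model}\label{3}
The goal of this section is a Liouville theorem for the Cartan group. It will follow from a regularity result for maps close to the identity.

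\subsection{The Cartan group}\label{3.1}
We realize $N$ as $\R^5$, with unit $0$ and left invariant fields
$$
X_1=\partial_1,\qquad X_2=\partial_2+\textstyle\sum_{j=3}^5p_j\partial_j,\qquad(p_3,p_4,p_5)=(x_1,\tfrac12x_1^2,x_1x_2).
$$
We declare $X_1,X_2$ to be an orthonormal frame of $\cH$, define $X_3,X_4,X_5$ as in \eqref{frame}, and let $\theta_1,\dots,\theta_5$ be the dual coframe. The $X_j$ are divergence free for Lebesgue measure, and the volume of $U_r:=U(0,r)$ is proportional to $r^{10}$. For $x\in\R^5$ we put $\bar x=(x_1,x_2)$. For an $\R^5$--valued function $u$, we write $Du$ for the $2\times2$--matrix $(X_ju_i)_{i,j\le2}$. Matrices carry the Euclidean norm $|\ |$ and the operator norm $\|\ \|$.

For $b\in\R^2$ put $X_b=b_1X_1+b_2X_2$ and $Z_b=[X_b,X_3]=b_1X_4+b_2X_5$. Each $A\in GL(2,\R)$ defines an automorphism $\Phi_A$ of $N$, with derivative
\begin{equation}\label{aut}
X_b\mapsto X_{Ab},\qquad X_3\mapsto(\det A)X_3,\qquad Z_b\mapsto(\det A)Z_{Ab}.
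\end{equation}
The first two components of $\Phi_A(x)$ are $A\bar x$, and $\delta_r=\Phi_{rI}$ multiplies distances by $r$. A map is called \textit{affine} if it has the form $L_y\circ\Phi_A$, where $L_y$ is a left translation.

View $u:N\to\R^5$ as the vector field $\sum u_k\partial_k$. For $i=1,2$ we get
\begin{equation}\label{E}
\begin{gathered}
{}[X_i,u]=(X_iu_1)X_1+(X_iu_2)X_2+\textstyle\sum_{j=3}^5(E_{ij}u)\partial_j,\\
E_{ij}u:=X_iu_j-p_jX_iu_2-\delta_{i2}\,dp_j(\bar u).
\end{gathered}
\end{equation}
So $Eu=0$ is the equation for infinitesimal automorphisms of $\cH$. We use two known facts.

(A) There is a finite dimensional space $\mathfrak c$ of polynomial infinitesimal automorphisms such that each distributional solution of $Ew=0$ on a connected open set is the restriction of an element of $\mathfrak c$. See \cite[Section 2]{Austin} and \cite{Lelmi}.

(B) A smooth diffeomorphism of $N$ onto itself which preserves $\cH$ is affine, compare \cite{CO}. Indeed, $N$ is the open cell of the homogeneous model $G/P$, where $G$ is the automorphism group of the split octonions. By \cite{Cartan}, see also \cite[1.5.2]{book}, the diffeomorphism is the restriction of an element of $G$. The stabilizer of the open cell is a proper closed subgroup of the connected group $G$. It contains the maximal parabolic subgroup $N\rtimes GL(2,\R)$, and so it equals this subgroup.

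\subsection{The pullback theorem}\label{3.2}
Let $f$ be a locally quasiconformal homeomorphism between open subsets of $N$. The following is known from \cite{Pansu,HK}, see also \cite{KMX}. Locally, $f$ has weak horizontal derivatives in $L^p$ for some $p>10$. They satisfy
\begin{equation}\label{contact}
X_if_j=p_j(\bar f)X_if_2\qquad(i=1,2,\ j=3,4,5).
\end{equation}
For almost all $x$, the matrix $Df(x)$ is invertible and $\delta_{1/r}(f(x)^{-1}f(x\delta_ry))$ converges to $\Phi_{Df(x)}(y)$ locally uniformly as $r\to0$. The volume derivative of $f$ is $|\det Df|^5$. In particular, if $f$ is $\eta$--quasisymmetric and orientation preserving, then for $K=2\eta(1)$ we have
\begin{equation}\label{cone}
|Df|^2\le K\det Df\qquad\text{almost everywhere.}
\end{equation}

Put $u=f-\id$, the difference being taken in $\R^5$. Since the $p_j$ have degree at most two, \eqref{contact} implies that on $U_3$, wherever $|\bar u|\le1$,
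\begin{equation}\label{quad}
|X_iu|\le C(|\bar u|+|Du|),\qquad|Eu|\le C(|\bar u|^2+|\bar u||Du|).
\end{equation}

Give $\theta_1,\dots,\theta_5$ the weights $1,1,2,3,3$, and add weights in wedge products. A form has weight $\ge w$ if all its components do. The \textit{Pansu pullback} $f_P^*$ is defined like the usual pullback, with $T_xf$ replaced by the map \eqref{aut} for $A=Df(x)$. We need the following case of the Pullback Theorem of \cite{KMX}.

(C) Let $\beta$ be a smooth one--form on $N$ such that $d\beta$ has weight $\ge4$. Let $\zeta$ be a smooth three--form with compact support in the domain of $f$, such that $\zeta$ has weight $\ge6$ and $d\zeta$ has weight $\ge9$. Then
$$
\int f_P^*d\beta\wedge\zeta=\int f_P^*\beta\wedge d\zeta.
$$

\subsection{A Caccioppoli inequality}\label{3.3}
For $a,b\in\R^2$, consider the polynomial
$$
R_{a,b}(B)=(\det B)(a^tBb)^2
$$
on $2\times2$--matrices. For a linear combination $R$ of such polynomials, put $Q_R(B)=R(B)-R(I)-R'(I)(B-I)$. We first show that integrals of $Q_R(Df)$ are of lower order.

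\begin{lem}\label{lower}
Let $R$ be as above and let $\ph$ be a smooth function supported in the interior of $U_2$. There is a constant $C$ with the following property. If $f=\id+u$ is locally quasiconformal near $U_2$ and $|u|\le1$ on $U_2$, then
$$
\left|\int\ph\,Q_R(Df)\right|\le C\int_{U_2}(|u|^2+|u||Du|).
$$
\end{lem}
\begin{pf}
We may assume that $R=R_{a,b}$. Put
$$
\om=(a_1\theta_1+a_2\theta_2)\wedge(a_1\theta_4+a_2\theta_5).
$$
The forms $\theta_1,\theta_2$ are closed, $d\theta_4=-\theta_1\wedge\theta_3$ and $d\theta_5=-\theta_2\wedge\theta_3$. So $\om$ is closed, and we write $\om=d\beta$. The form $\om$ has weight four, vanishes on $\Lambda^2T^{-2}N$, and satisfies $\om(X_c,Z_b)=(a^tc)(a^tb)$. Next, define
\begin{align*}
S&=\ph\,X_b\wedge Z_b-(X_b\ph)\,X_b\wedge X_3+(X_b^2\ph)\,X_1\wedge X_2,\\
W&=(Z_b\ph-X_3X_b\ph)X_b+(X_2X_b^2\ph)X_1-(X_1X_b^2\ph)X_2.
\end{align*}
For left invariant fields $\xi,\xi'$, a test function $\psi$ and any smooth one--form $\sigma$, integration by parts gives
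$$
\int\psi\,d\sigma(\xi,\xi')=\int\sigma\big((\xi'\psi)\xi-(\xi\psi)\xi'-\psi[\xi,\xi']\big).
$$
When this is applied to the three terms of $S$, the multiples of $Z_b$ and $X_3$ cancel, and we obtain
\begin{equation}\label{SW}
\int d\sigma(S)=\int\sigma(W).
\end{equation}
Let $\zeta$ be the contraction of $S$ with the volume form. It has weight $\ge6$. By \eqref{SW}, $d\zeta$ is the contraction of the horizontal field $W$ with the volume form, so it has weight nine. By \eqref{aut} we have $(f_P^*\om)(S)=\ph R(Df)$. Hence (C) reads
$$
\int\ph R(Df)=\int\beta_{f(x)}(Wf(x))\,dx.
$$
The integrand on the right is linear in the derivatives of $f$. We insert $f=\id+u$ and expand the coefficients of $\beta$. By \eqref{SW} and \eqref{quad}, we get
\begin{equation}\label{expand}
\int\ph R(Df)=\int\ph R(I)+\int(\cL_u\beta)(W)+O\left(\int_{U_2}|u|^2+|u||Du|\right).
\end{equation}
Here the Lie derivative $(\cL_u\beta)(W)$ involves only $u$ and $Wu$.

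We claim that there are test functions $\psi_{ij}$, supported in $U_2$ and independent of $u$, such that
\begin{equation}\label{linear}
\int(\cL_u\beta)(W)=\int\ph\,R'(I)(Du)+\sum\int\psi_{ij}E_{ij}u.
\end{equation}
Both sides involve only $u$ and its first horizontal derivatives, so by density we may assume that $u$ is smooth. By \eqref{SW}, the left hand side then equals $\int(\cL_u\om)(S)$. Put $m=Du$ and $T\xi=[\xi,u]$. Write $\equiv$ for equality up to linear differential operators applied to $Eu$. By \eqref{E} we have $TX_b\equiv X_{mb}$. Since $T$ is a derivation for the Lie bracket, it follows that
$$
TX_3\equiv(\tr m)X_3\mod\cH,\qquad TZ_b\equiv Z_{mb}+(\tr m)Z_b\mod T^{-2}N.
$$
For left invariant fields, $(\cL_u\om)(\xi,\xi')=\om(T\xi,\xi')+\om(\xi,T\xi')$. Thus $(\cL_u\om)(X_1,X_2)\equiv0$ and $(\cL_u\om)(X_b,X_3)\equiv0$, while
$$
(\cL_u\om)(X_b,Z_b)\equiv2(a^tmb)(a^tb)+(\tr m)(a^tb)^2=R'(I)(m).
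$$
Integrating the terms containing $Eu$ by parts gives \eqref{linear}. The lemma follows from \eqref{expand}, \eqref{linear} and the second estimate in \eqref{quad}.\qed
\end{pf}

Now we exploit the fact that $R_{a,b}(B)\ge0$ whenever $\det B\ge0$.

\begin{prop}\label{cacc}
For each $K\ge2$ there is a constant $C$ such that each $f=\id+u$ as in Lemma \ref{lower} which satisfies \eqref{cone} also satisfies
$$
\int_{U_1}|Du|^2\le C\int_{U_2}(|u|^2+|u||Du|).
$$
\end{prop}
\begin{pf}
Take $\ph\ge0$ with $\ph=1$ on $U_1$. By Lemma \ref{lower}, it suffices to find $R$ and $c>0$ such that $Q_R(B)\ge c|B-I|^2$ on the closed cone $\mathcal K=\{|B|^2\le K\det B\}$. Put
\begin{align*}
R_1(B)&=(\det B)|B|^2,\\
R_2(B)&=(\det B)\big(B_{12}^2+B_{21}^2+(B_{11}+B_{12}-B_{21}-B_{22})^2\big).
\end{align*}
Both are sums of polynomials $R_{a,b}$. We have $Q_{R_2}=R_2\ge0$ on $\mathcal K$, with equality only for multiples of $I$. The Hessian of $R_2$ at $I$ is positive semidefinite with kernel $\R I$. On the other hand,
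$$
Q_{R_1}(sI)=2(s^4-4s+3)=2(s-1)^2(s^2+2s+3)\ge4(s-1)^2.
$$
Let $R=R_1+\Lambda R_2$. For large $\Lambda$, the Hessian of $Q_R$ at $I$ is positive definite. This gives the estimate on an open neighborhood of $I$ in $\mathcal K$, and it persists there if $\Lambda$ is increased. For large $B\in\mathcal K$ the estimate holds for all $\Lambda\ge0$, since $Q_{R_1}(B)\ge|B|^4/K-C(1+|B|)$. The remaining part of $\mathcal K$ is compact, and there $Q_{R_1}$ is positive on the zero set of $R_2$. So $Q_R$ is positive on this part if $\Lambda$ is large enough.\qed
\end{pf}

\subsection{Decay of the excess}\label{3.4}
For a quasisymmetric homeomorphism $f$ of $N$, define
$$
e(f,x,r)=\inf_{A\in GL(2,\R)}\left(\frac1{|U_r|}\int_{U(x,r)}|A^{-1}Df-I|^2\right)^{1/2}.
$$
This does not change if $f$ is followed by an affine map. Composing on the other side with a translation or a dilation just moves the ball. We will use the Poincar\'e inequality on balls \cite{Jerison}, and the fact that a sequence which is bounded in $L^2$ together with its horizontal derivatives is precompact in $L^2_{\rm loc}$, see \cite{HaK}.

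\begin{lem}\label{decay}
For each $\eta$ there are $\ep,\tau\in(0,1)$ such that each orientation preserving $\eta$--quasisymmetric homeomorphism $f$ of $N$ has the following properties.

\noindent(i) If $e(f,x,r)<\ep$, then $e(f,x,\tau r)\le\frac12e(f,x,r)$.

\noindent(ii) If $e(f,x,1)<\ep$ for all $x$ in an open set, then $f$ is of class $C^1_\cH$ on this set.
\end{lem}
\begin{pf}
(i) The number $\tau\le1/3$ will be specified below. If no $\ep$ works, there are counterexamples $f_k=\id+u_k$ with $x=0$, $r=3$ and $0<e(f_k,0,3)\to0$. For an almost optimal matrix $A_k$, the product $A_k^{-1}Df_k$ is close to $I$ on a set of positive measure. So by \eqref{cone}, $\det A_k>0$ and $\|A_k\|\|A_k^{-1}\|$ is bounded. Composing with $\Phi_{A_k}^{-1}$ and changing $\eta$, we may assume that
$$
\la_k:=|U_3|^{-1/2}\|Du_k\|_{L^2(U_3)}\le2e(f_k,0,3).
$$
The group law is triangular in our coordinates. So after composing with a left translation, we may also assume that $u_k$ has mean value zero on $U_3$.

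We first check that $u_k\to0$ uniformly on $U_3$. By the Poincar\'e inequality, $\|\bar u_k\|_{L^2(U_3)}\le C\la_k$. Passing to a subsequence, we can write $f_k=L_{y_k}\circ\delta_{t_k}\circ h_k$, where $h_k$ converges locally uniformly to a quasisymmetric embedding $h$. Then $\bar y_k+t_k\bar h_k\to\bar x$ in $L^2(U_3)$. As $\bar h$ is not constant on $U_3$, both $t_k$ and $\bar y_k$ converge, so $\bar u_k\to0$ uniformly. Now \eqref{quad} and the Poincar\'e inequality give, for large $k$,
\begin{equation}\label{bounds}
\|u_k\|_{L^2(U_3)}+\|X_iu_k\|_{L^2(U_3)}\le C\la_k,\qquad\|Eu_k\|_{L^1(U_3)}\le C\la_k^2,
\end{equation}
with a universal constant $C$. In particular, $f_k\to\id$ in $L^2(U_3)$. Hence $y_k$ converges, and $u_k\to0$ uniformly.

By \eqref{bounds}, a subsequence of $u_k/\la_k$ converges in $L^2_{\rm loc}$ in the interior of $U_3$ to a solution of $Ew=0$ with $\|w\|_{L^2(U_3)}\le C$. By (A) we have $w\in\mathfrak c$. Since $\mathfrak c$ is finite dimensional, there is a universal constant $C_0$ with
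\begin{equation}\label{Dw}
|Dw(x)-Dw(0)|\le C_0\,d(0,x)\qquad\text{on }U_3.
\end{equation}

Let $\id+\tilde u_k$ be the map $f_k$ followed by the flow of $w$ for time $-\la_k$. This flow preserves $\cH$ and equals $\id-\la_kw+O(\la_k^2)$ in $C^1$ on bounded sets. Hence $\tilde u_k\to0$ uniformly on $U_2$, and in $L^2(U_2)$ we have
$$
\tilde u_k=o(\la_k),\qquad D\tilde u_k=Du_k-\la_kDw+o(\la_k).
$$
The maps $\id+\tilde u_k$ satisfy \eqref{cone} with a fixed $K$. Proposition \ref{cacc} therefore shows that $D\tilde u_k=o(\la_k)$ in $L^2(U_1)$. Thus $Du_k/\la_k\to Dw$ in $L^2(U_1)$. Taking $A=I+\la_kDw(0)$ and using \eqref{Dw}, we get
$$
e(f_k,0,3\tau)\le(3C_0\tau+o(1))\la_k.
$$
This is a contradiction if $\tau$ is chosen such that $3C_0\tau<1/4$.

(ii) By (i), $e(f,x,\tau^n)<2^{-n}\ep$ for all $n$. Let $A_n(x)$ be a matrix which realizes this inequality, and let $B_n(x)$ be the mean value of $Df$ on $U(x,\tau^n)$. Then $B_n$ is continuous, and
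$$
|A_n^{-1}B_n-I|\le2^{-n}\ep,\qquad|A_n^{-1}B_{n+1}-I|\le\tau^{-5}2^{-n}\ep.
$$
So for large $n$, the matrix $B_n$ is invertible and $|B_n^{-1}B_{n+1}-I|\le C2^{-n}$. Hence $B_n$ converges locally uniformly to a continuous function with values in $GL(2,\R)$. This function equals $Df$ almost everywhere. By \eqref{contact}, all the weak derivatives $X_if_j$ are continuous. The chain rule along horizontal $C^1$--curves follows by mollification with left translations.\qed
\end{pf}

\subsection{A Liouville theorem}\label{3.5}
A given quasisymmetric map need not have small excess. We therefore apply Lemma \ref{decay} to conjugates of small translations.

\begin{thm}\label{liouville}
Any quasisymmetric homeomorphism $f:N\to N$ is affine.
\end{thm}
\begin{pf}
For $y\in N$ put $h_y=f^{-1}\circ L_y\circ f$. These maps define a continuous action of $N$. They preserve orientation and are $\eta$--quasisymmetric for a fixed $\eta$.

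Let $x$ vary in a compact set and put $h=L_x^{-1}\circ h_y\circ L_x$. As $y\to0$, we have $h\to\id$ uniformly on $U_2$ and uniformly in $x$. By \eqref{cone}, $\int_{U_2}|Dh|^{10}\le K^5|h(U_2)|$ stays bounded. So Proposition \ref{cacc} shows that $e(h_y,x,1)\to0$ uniformly in $x$. By Lemma \ref{decay}, $h_y$ is of class $C^1_\cH$ on any given bounded open set, provided that $y$ is small enough.

For arbitrary $y=\exp\xi$, we have $h_y=(h_{\exp(\xi/n)})^n$. The images of a bounded set under the maps $h_{\exp t\xi}$ with $0\le t\le1$ stay in a bounded set. Taking $n$ large, we see that $h_y$ is of class $C^1_\cH$ everywhere, and so is its inverse $h_{y^{-1}}$. By Theorem \ref{C1} and (B), $h_y$ is affine.

Thus $y\mapsto h_y$ is a continuous homomorphism from $N$ to the Lie group $N\rtimes GL(2,\R)$, and hence smooth. Since $f^{-1}(yf(0))=h_y(0)$, the map $f^{-1}$ is smooth. By symmetry $f$ is smooth, too. It preserves $\cH$ by \eqref{contact}, so it is affine by (B).\qed
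\end{pf}

\section{Distributions with curvature}\label{4}
Let $f:M\to M'$ be locally quasiconformal. Theorem \ref{liouville} implies that $f$ is almost affine on all small balls. We will improve this to an estimate by a power of the radius, which allows us to apply Theorem \ref{C1}.

\subsection{Rescaling}\label{4.1}
The problem is local. We may thus assume that there is a smooth map $\pi:M\to\R^2$ whose derivative is bijective on $\cH$. Let $Y_1,Y_2$ be the frame of $\cH$ which projects to the standard basis, and declare it to be orthonormal. Then $\pi$ maps each small ball $U(x,r)$ onto the disc of radius $r$ around $\pi(x)$. We make the same choices on $M'$, assume that $f$ is $\eta$--quasisymmetric, and put $F=\pi'\circ f$. From now on, centers of balls lie in a fixed compact set, radii are small, and constants are uniform in both.

Define maps $\Theta_{x,r}$ from neighborhoods of $0\in N$ to $M$ by
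$$
\Theta_{x,r}\big(\exp\textstyle\sum t_jX_j\big)=\exp\big(\sum r^{w_j}t_jY_j\big)(x),\qquad(w_j)=(1,1,2,3,3).
$$
Since $Y_3,Y_4,Y_5$ project to zero, we have $\pi(\Theta_{x,r}(y))=\pi(x)+r\bar y$. Let $d_{x,r}$ be the pullback of the distance $d/r$. The fields $Y_1,Y_2$ are free up to step three. So the nilpotent approximation and the ball--box theorem \cite{RS,NSW,Bellaiche} give the following statements on each bounded subset of $N$, uniformly in $x$ as $r\to0$. The map $\Theta_{x,r}$ is an embedding, the distances $d_{x,r}$ converge uniformly to the distance of $N$, and
\begin{equation}\label{approx}
\begin{gathered}
r\,\Theta_{x,r}^*Y_i=X_i+O(r)\quad\text{in }C^\infty\qquad(i=1,2),\\
C^{-1}|y-z|\le d_{x,r}(y,z)\le C|y-z|^{1/3}.
\end{gathered}
\end{equation}
Moreover, for fixed $R$, the ball $U(x,Rr)$ lies in the image of a fixed bounded set.

\subsection{Approximation by linear maps}\label{4.2}
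We call $A\in GL(2,\R)$ \textit{$\ep$--admissible for $(x,r)$} if
$$
|A^{-1}(F(y)-F(x))-(\pi(y)-\pi(x))|\le\ep r\qquad\text{for all }y\in U(x,r).
$$
Let $b(x,r)$ be the infimum of the numbers $\ep$ for which such a matrix exists, and put
$$
b^*(x,r)=\sup\{b(y,s):d(x,y)+s\le r\}.
$$

\begin{lem}\label{adm}
(i) As $r\to0$, we have $b(x,r)\to0$ uniformly in $x$.

\noindent(ii) If $\ep$ is small and $A$ is $\ep$--admissible for $(x,r)$, then
$$
C^{-1}r\|A\|\le\diam f(U(x,r))\le Cr\|A^{-1}\|^{-1}.
$$

\noindent(iii) If in addition $d(x,y)\le r/2$ and $A'$ is $\ep$--admissible for $(y,r/2)$, then $\|A^{-1}A'-I\|\le C\ep$.
\end{lem}
\begin{pf}
(i) Take any sequences $x_k$ and $r_k\to0$. Let $s_k$ be the distance between the images under $f$ of $x_k$ and $\exp(r_kY_1)(x_k)$. The maps $(\Theta'_{f(x_k),s_k})^{-1}\circ f\circ\Theta_{x_k,r_k}$ are $\eta$--quasisymmetric for the rescaled distances, and they are normalized at two points. By \ref{4.1} and the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a quasisymmetric embedding $N\to N$ fixing $0$. This embedding is proper and open, and hence surjective. By Theorem \ref{liouville} it equals some $\Phi_A$. The first two components show that, along the subsequence, $(s_k/r_k)A$ is $o(1)$--admissible for $(x_k,r_k)$.

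(ii) Put $\Delta=\diam f(U(x,r))$. Let $\Xi$ be the matrix with columns $r^{-1}(F(\exp(rY_i)(x))-F(x))$. Then $|A^{-1}\Xi-I|\le2\ep$, so $\|A\|\le2\|\Xi\|\le C\Delta/r$. By quasisymmetry, $f(U(x,r))$ contains the ball of radius $c\Delta$ around $f(x)$, for some $c=c(\eta)>0$. So $A^{-1}$ maps the disc of radius $c\Delta$ into the disc of radius $2r$. This is the second inequality.

(iii) Form $\Xi$ as in (ii), but for $(y,r/2)$. Then $A^{-1}\Xi$ and $A'^{-1}\Xi$ both differ from $I$ by at most $C\ep$.\qed
\end{pf}

\subsection{A rate of approximation}\label{4.3}
In the next proof we have no control of derivatives, so we use Young's integral \cite{Young}. If $\ph$ and $\psi$ are H\"older continuous of exponent $2/3$ on $[0,1]$, then the Riemann--Stieltjes integral $\int\ph\,d\psi$ exists and is bounded by $C\|\ph\|_{C^{2/3}}\|\psi\|_{C^{2/3}}$.

\begin{lem}\label{rate}
There are $\tau\in(0,1)$ and $\sigma>0$ such that for all $x$ and all small $r$,
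$$
b(x,\tau r)\le\tfrac12b^*(x,r)+r^\sigma.
$$
\end{lem}
\begin{pf}
Let $\kappa>0$ be a H\"older exponent of $f$ and fix $0<\sigma<\min(\kappa,1/4)$. The number $\tau<1/10$ will be specified below. Suppose that the inequality fails for $x_k$ and $r_k\to0$, and put $\la_k=b^*(x_k,r_k)$. Then $\la_k\to0$ by Lemma \ref{adm}. Since $b(x_k,\tau r_k)\le\la_k$, we also have $\la_k>r_k^\sigma$.

Let $A_k$ be $2\la_k$--admissible for $(x_k,r_k)$. Put $s_k=r_k\|A_k\|$ and $\hat A_k=A_k/\|A_k\|$. By part (ii) of Lemma \ref{adm}, the $\hat A_k$ lie in a compact subset of $GL(2,\R)$ and $s_k\le Cr_k^\kappa$. Hence
\begin{equation}\label{small}
s_k+r_k^{1/4}=o(\la_k).
\end{equation}
We use the charts $\Theta_{x_k,r_k}$ on $M$ and $\Theta'_{f(x_k),s_k}\circ\Phi_{\hat A_k}$ on $M'$. Let $f_k$, $d_k$ and $d_k'$ be the expressions of $f$, $d/r_k$ and $d'/s_k$ in these charts. The estimate for distances in \eqref{approx} holds for both $d_k$ and $d_k'$. We have $f_k(0)=0$ and
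$$
\bar f_k(y)=r_k^{-1}A_k^{-1}\big(F(\Theta_{x_k,r_k}(y))-F(x_k)\big)=:\bar y+\la_kv_k(y),
$$
where $|v_k|\le2$ on the unit ball of $d_k$.

\textit{Step 1: H\"older bounds.} Let $y\neq z$ be points at $d_k$--distance at most $1/4$ from $0$. Choose $n\ge1$ with $2^{-n-1}<d_k(y,z)\le2^{-n}$. For $l=1,\dots,n$, choose a $2\la_k$--admissible matrix $A_kP_l$ for $(\Theta_{x_k,r_k}(y),2^{-l}r_k)$. Applying part (iii) of Lemma \ref{adm} $n$ times, we get for large $k$
$$
\|P_n-I\|\le(1+C\la_k)^n-1\le C'\la_k2^{n/4}.
$$
By admissibility, $\bar f_k(z)-\bar f_k(y)=P_n(\bar z-\bar y+O(\la_k2^{-n}))$. Together with part (ii) of Lemma \ref{adm}, this gives
\begin{equation}\label{holder}
|v_k(z)-v_k(y)|+d_k'(f_k(y),f_k(z))\le C\,d_k(y,z)^{3/4}.
\end{equation}
In view of \eqref{approx}, a subsequence of $v_k$ converges uniformly on $U_{1/5}\subset N$ to a continuous function $v=(w_1,w_2)$. It satisfies $|v|\le2$ and $v(0)=0$.

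\textit{Step 2: The equation for the limit.} Let $\ga:[0,1]\to U_{1/5}$ be a piecewise smooth curve which starts at $0$ and is horizontal for $N$. Let $\ga_k$ be the curve starting at $0$ with $\bar\ga_k=\bar\ga$ which is horizontal for $\Theta_{x_k,r_k}^*\cH$. By \eqref{approx} we have $|\ga_k-\ga|=O(r_k)$. Put $c_k=f_k\circ\ga_k$. By \eqref{approx} and \eqref{holder},
\begin{equation}\label{end}
|c_k(1)-f_k(\ga(1))|=O(r_k^{1/4}).
\end{equation}
The curves $\ga_k$ are uniformly Lipschitz for $d_k$. So by \eqref{holder}, the curves $c_k$ are uniformly H\"older of exponent $3/4$ for $d_k'$. Likewise, $v_k\circ\ga_k$ is bounded in $C^{3/4}$, and hence it converges to $v\circ\ga$ in $C^{2/3}$.

In our chart, $\cH'$ is the common kernel of forms $dx_j-\sum_{i\le2}p^k_{ji}dx_i$ for $j=3,4,5$, with $p^k_{ji}=\delta_{i2}p_j+O(s_k)$ in $C^1$. Integrating along an almost shortest horizontal curve shows that
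$$
\Big|z_j-y_j-\sum_ip^k_{ji}(y)(z_i-y_i)\Big|\le C\,d_k'(y,z)^2.
$$
Apply this to consecutive points of $c_k$ for a partition of $[0,1]$. The errors are of order $|\Delta t|^{3/2}$, so their sum tends to zero with the mesh. Thus, in the sense of Young,
$$
c_{k,j}(1)=\sum_i\int p^k_{ji}(c_k)\,dc_{k,i}=\int p_j(\bar c_k)\,dc_{k,2}+O(s_k).
$$
We insert $\bar c_k=\bar\ga+\la_kv_k\circ\ga_k$, subtract $\ga_j(1)=\int p_j(\bar\ga)d\ga_2$, and divide by $\la_k$. By \eqref{small} and \eqref{end}, at the point $y=\ga(1)$ the limit
$$
w_j(y):=\lim_k\frac{f_{k,j}(y)-y_j}{\la_k}=\int_\ga dp_j(v)\,dx_2+\int_\ga p_j\,dw_2
$$
exists. In particular, the right hand side depends only on $y$ and not on $\ga$. Put $h_j=w_j-p_jw_2$. Integration by parts gives
$$
h_j(y)=\int_\ga(\partial_1p_j)(w_1\,dx_2-w_2\,dx_1).
$$
Each interior point of $U_{1/5}$ is reached by such a curve $\ga$ of length less than $1/5$. Hence $h_j$ is defined there and is bounded by a universal constant. Extending curves by short arcs, we see that $h_j$ is continuous and satisfies
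$$
X_1h_j=-(\partial_1p_j)w_2,\qquad X_2h_j=(\partial_1p_j)w_1.
$$
By \eqref{E}, these equations say exactly that $w=(w_1,\dots,w_5)$ is a distributional solution of $Ew=0$.

\textit{Step 3: Conclusion.} By (A), $w$ lies in a fixed bounded subset of $\mathfrak c$. Put $m=Dw(0)$. Since $y_j=O(d(0,y)^2)$ for $j\ge3$, Taylor's formula gives $|v(y)-m\bar y|\le C_1d(0,y)^2$, with a universal constant $C_1$. Now
$$
(I+\la_km)^{-1}\bar f_k(y)-\bar y=\la_k(I+\la_km)^{-1}(v_k(y)-m\bar y).
$$
Using the matrix $A_k(I+\la_km)$, we conclude that $b(x_k,\tau r_k)\le(C_1\tau+o(1))\la_k$. This is a contradiction if $\tau$ is chosen such that $C_1\tau<1/2$.\qed
\end{pf}

\begin{prop}\label{reg}
Any locally quasiconformal homeomorphism $f:M\to M'$ is of class $C^1_\cH$.
\end{prop}
\begin{pf}
If $d(x,y)+s\le\tau r$, then $d(x,y)+s/\tau\le r$, and so $b^*(y,s/\tau)\le b^*(x,r)$. Applying Lemma \ref{rate} to $(y,s/\tau)$ and taking the supremum, we get
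$$
b^*(x,\tau r)\le\tfrac12b^*(x,r)+r^\sigma.
$$
By iteration, $b^*(x,r)<Cr^\nu$ for some $\nu>0$.

For large $n$, choose a $C2^{-n\nu}$--admissible matrix $A_n(x)$ for $(x,2^{-n})$. By part (iii) of Lemma \ref{adm},
$$
\|A_n(x)^{-1}A_{n+1}(y)-I\|\le C2^{-n\nu}\qquad\text{if }d(x,y)\le2^{-n-1}.
$$
For $y=x$, this shows that $A_n(x)$ converges to an invertible matrix $A(x)$, with $\|A_n(x)^{-1}A(x)-I\|\le C2^{-n\nu}$. For general $y$, it then shows that $A$ is continuous. Admissibility gives
$$
F(y)-F(x)=A(x)(\pi(y)-\pi(x))+O(d(x,y)^{1+\nu}),
$$
and by part (ii) of Lemma \ref{adm}, $f$ is locally Lipschitz.

Let $\ga$ be a horizontal $C^1$--curve. Then $f\circ\ga$ is Lipschitz for $d'$, so it is absolutely continuous and horizontal almost everywhere. Its projection $F\circ\ga$ has the continuous derivative $A(\ga)(\pi\circ\ga)'$. Hence $f\circ\ga$ is $C^1$, and its derivative is the horizontal lift of this vector.\qed
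\end{pf}

\subsection{The main result}\label{4.4}
Following \cite{CS}, a \textit{generalized contact form} is a local section $\al$ of $(T^{-2}M)^*$ with kernel $\cH$. The metric $g_\al$ of \cite{CS} is built from $\al$ by operations which commute with smooth diffeomorphisms. It is proved there that $g_{\la\al}=\la^2g_\al$ for each nowhere vanishing smooth function $\la$, and that $[g_\al]$ is Nurowski's conformal class.

\begin{thm}\label{main}
Let $\cH$ and $\cH'$ be generic rank two distributions on five--manifolds $M$ and $M'$. Let $f:M\to M'$ be a homeomorphism which is locally quasiconformal for the Carnot--Carath\'eodory distances. Then $f$ is a smooth diffeomorphism and $Tf(\cH)=\cH'$.

For any generalized contact forms $\al$ on $M$ and $\al'$ on $M'$, there is a nowhere vanishing smooth function $\la$ such that, where both sides are defined,
$$
f^*\al'=\la\al\qquad\text{and}\qquad f^*g_{\al'}=\la^2g_\al.
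$$
In particular, Nurowski's conformal structure depends only on the local quasiconformal class of the metric space $(M,d)$.
\end{thm}
\begin{pf}
By Proposition \ref{reg}, both $f$ and $f^{-1}$ are of class $C^1_\cH$. So the first statement follows from Theorem \ref{C1}. Then $Tf$ maps $T^{-2}M$ onto $T^{-2}M'$. Hence $f^*\al'$ is a generalized contact form, and it can be written as $\la\al$. Finally, $f^*g_{\al'}=g_{f^*\al'}=\la^2g_\al$ by \cite{CS}.\qed
\end{pf}

Conversely, a smooth equivalence of distributions is locally bi--Lipschitz. So the locally quasiconformal homeomorphisms, the locally bi--Lipschitz homeomorphisms and the smooth equivalences are the same maps. Cartan's results on smooth equivalences \cite{Cartan,book} therefore have the following consequences. The first of them contains the regularity conjecture of \cite{KMX} for the Cartan group.

\begin{cor}
(i) Any locally quasiconformal homeomorphism between connected open subsets of $N\subset G/P$ is the restriction of an element of the split group $G$ of type $G_2$.

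\noindent(ii) The metric space $(M,d)$ is locally quasiconformally equivalent to its tangent cone $N$ if and only if the curvature of the canonical Cartan connection of $\cH$ vanishes.

\noindent(iii) If $M$ is connected, then its locally quasiconformal homeomorphisms form a Lie group of dimension at most $14$, which acts by conformal isometries of Nurowski's structure.
\end{cor}

\end{document}
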